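\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\fe}{\mathfrak e}
\newcommand{\wh}{\widehat}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Inviscid damping in three dimensions]{Nonlinear inviscid damping for three-dimensional hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional incompressible Euler equations near a steady linear flow with two expanding directions and one contracting direction. For almost every lattice of periods, we prove that all small periodic perturbations of Gevrey regularity generate global smooth solutions. Their velocity returns to the linear flow exponentially fast, while their vorticity grows exponentially. No symmetry is assumed, and the velocity estimates hold for the Navier--Stokes equations uniformly in the viscosity. The condition on the signs of the eigenvalues is necessary. In two dimensions, finite regularity suffices. The proof uses the exponential mixing of the background flow as a damping mechanism, together with an energy estimate for the Lagrangian displacement that controls the Kelvin--Helmholtz instability of the stretched vortex layers.
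\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the incompressible Euler ($\nu=0$) and Navier--Stokes ($\nu>0$) equations
\begin{equation}\label{eq:NS}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \dv u=0,
\end{equation}
on $\R^d$, where $d=3$ unless stated otherwise. For any symmetric traceless matrix $A$, the \emph{straining flow} $u=Ax$, $p=-\frac12|Ax|^2$ is a steady solution. We choose axes so that
$$A=\operatorname{diag}(\lambda_1,\dots,\lambda_d),\qquad \lambda_1\geqslant\dots\geqslant\lambda_d .$$
Writing $u=Ax+v$ and $p=-\frac12|Ax|^2+q$ gives
\begin{equation}\label{eq:pert}
\left\{
\begin{aligned}
&\partial_tv+Ax\cdot\nabla v+Av+v\cdot\nabla v+\nabla q=\nu\Delta v,\qquad \dv v=0,\\
&v|_{t=0}=v_0 .
\end{aligned}\right.
\end{equation}
Throughout, $v_0$ is smooth, divergence free, periodic with respect to a lattice $\Lambda$, and of zero mean. A \emph{solution} is a smooth pair $(v,q)$ which at time $t$ is periodic with respect to $e^{tA}\Lambda$. The periodic cell keeps its volume, so the perturbation cannot decay by spreading out. This is the classical setting of rapid distortion theory \cite{BP}.

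For planar flows, a periodic perturbation can decay with no viscosity at all \cite{BM}. This is called \emph{nonlinear inviscid damping}. Whether it can occur for the three-dimensional Euler equations, for an open set of perturbations of some steady flow, has to our knowledge remained open. Even the global existence of the perturbed solutions is part of the question. The purpose of this article is to give a positive answer.

Let $\Gamma=\{k:\ k\cdot\Lambda\subset2\pi\Z\}$ be the dual lattice. We assume that the contracting direction is Diophantine: for some $c>0$ and some integer $\tau\geqslant1$,
\begin{equation}\label{eq:dio}
|k_d|\geqslant c|k|^{-\tau},\qquad k\in\Gamma\setminus\{0\}.
\end{equation}
Almost every lattice has this property. For a fixed $\theta\in(0,1]$, we use the Gevrey norms
\begin{equation}\label{eq:norm}
\|f\|_{\varrho,\alpha}^2=\sum_{k\in\Gamma\setminus\{0\}}|k|^{2\alpha}e^{2\varrho|k|^\theta}|\wh f(k)|^2,\qquad \|f\|_\varrho=\|f\|_{\varrho,0}.
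\end{equation}

\begin{theo}\label{thm:main}
Let $d=3$ and $\lambda_2>0$, and let $\Lambda$ satisfy \eqref{eq:dio}. Let $\varrho_0>0$ and
\begin{equation}\label{eq:theta}
\frac{\lambda_1}{\lambda_1+2\lambda_2}<\theta\leqslant1 .
\end{equation}
There are $\varepsilon_0,C>0$ such that the following holds for every $\nu\in[0,1]$.

If $\varepsilon:=\|v_0\|_{\varrho_0}\leqslant\varepsilon_0$, then \eqref{eq:pert} has a unique solution on $[0,\infty)$, and
\begin{equation}\label{eq:decay}
\|v(t)\|_{L^\infty}\leqslant\frac{C\varepsilon\, e^{-\lambda_2t}}{1+\nu e^{2|\lambda_3|t}},\qquad
\|v_3(t)\|_{L^\infty}\leqslant\frac{C\varepsilon\, e^{-(\lambda_1+3\lambda_2)t}}{1+\nu e^{2|\lambda_3|t}} .
\end{equation}
If $\nu=0$, there is a $\Lambda$-periodic field $\Omega_\infty$ such that the vorticity $\omega=\curl v$ satisfies
\begin{equation}\label{eq:scatt}
\big\|e^{-tA}\omega(t,e^{tA}\,\cdot)-\Omega_\infty\big\|_{\varrho_0/4}\leqslant C\varepsilon^2e^{-2\lambda_2t},\qquad t\geqslant0.
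\end{equation}
If in addition $v_0\neq0$, then $\inf_{t\geqslant0}e^{-\lambda_2t}\|\omega(t)\|_{L^\infty}>0$.
\end{theo}

Thus, for $\nu=0$, vortex stretching acts on every nonzero small perturbation for all time, and yet no singularity forms. By \eqref{eq:scatt}, the vorticity grows at the full rate $e^{\lambda_1t}$ as soon as the first component of $\curl v_0$ is large compared with $\varepsilon^2$. For $\nu>0$, the admissible size of the data is independent of $\nu$, and dissipation sets in after a time of order $\log(1/\nu)$.

By scaling, a strong enough strain prevents blow-up for data of any size.

\begin{coro}\label{cor:large}
Let $v_0$ be a real analytic, divergence free, $2\pi\Z^3$-periodic field of zero mean. For almost every symmetric traceless matrix $A$ with $\det A<0$, there is $\kappa_0$ such that, for all $\kappa\geqslant\kappa_0$ and $\nu\in[0,1]$, equation \eqref{eq:NS} with initial datum $\kappa Ax+v_0$ has a global smooth solution $u$, and $\|u(t)-\kappa Ax\|_{L^\infty}$ decays exponentially.
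\end{coro}

The sign condition is necessary, and the arithmetic condition cannot simply be dropped.

\begin{prop}\label{prop:nec}
Let $d=3$ and $\nu=0$. Assume that $\lambda_2\leqslant0$, or that $k_3=0$ for some $k\in\Gamma\setminus\{0\}$. Then there are arbitrarily small trigonometric data for which $\|v(t)\|_{L^\infty}$ does not tend to $0$.
\end{prop}

In the plane, a finite number of derivatives is enough.

\begin{theo}\label{thm:2d}
Let $d=2$ and $\lambda_1>0$, and let $\Lambda$ satisfy \eqref{eq:dio}. There are an integer $M$ and $\varepsilon_0,C>0$ such that, if $\nu\in[0,1]$ and $\|v_0\|_{H^M}\leqslant\varepsilon_0$, the solution of \eqref{eq:pert} is global and $\|v(t)\|_{L^\infty}\leqslant Ce^{-\lambda_1t}\|v_0\|_{H^M}$.
\end{theo}

\subsection{Exponential mixing as a damping mechanism}
Our starting point is the work of Chaubet, Han-Kwan and Rivi\`ere \cite{CHR} on Vlasov equations over Anosov manifolds. They use the exponential mixing of a hyperbolic background flow to make the self-induced field decay. They close the nonlinear problem with two norms adapted to the stable and unstable directions: a low-order norm that stays bounded, and a top-order norm that may grow. We borrow this scheme.

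Here the background flow sends a frequency $k$ to $e^{-tA}k$, and \eqref{eq:dio} gives
\begin{equation}\label{eq:mix}
|e^{-tA}k|\geqslant c\,e^{|\lambda_d|t}|k|^{-\tau}.
\end{equation}
This is exponential mixing with a loss of derivatives. It can be Anosov mixing in the literal sense. Embed the ring of integers of a totally real cubic field in $\R^3$ as a lattice $\Lambda$, and let $e^A$ be multiplication by a totally positive unit with two conjugates larger than $1$. Then \eqref{eq:dio} holds with $\tau=2$, and $e^A$ is an Anosov automorphism of $\R^3/\Lambda$. Lattices of this kind are used to simulate extensional flows \cite{KR,Dob}.

Unlike in \cite{CHR}, the coupling gains only one derivative, and the perturbation is far from small in the Lipschitz norm: $\|\nabla v\|_{L^\infty}$ grows like $\varepsilon e^{\lambda_1t}$. The usual energy method then allows a doubly exponential growth. Overcoming this is the main point of the article.

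\subsection{Earlier results in three dimensions}
The linearization of \eqref{eq:pert} is solved by plane waves, and a single wave solves the nonlinear equation exactly \cite{BP,CC}. Layers of exponentially growing vorticity are observed in simulations of the Euler equations \cite{Bra} and have been modelled by exact solutions made of a strain and a shear \cite{AKM}. Theorem~\ref{thm:main} shows that this behaviour holds for an open set of fully three-dimensional perturbations. It is compatible with the short-wave instability of hyperbolic stagnation points \cite{FV,LH}, which concerns the operator norm of the linearized evolution without loss of regularity.

The closest global results for the Euler equations that we know of concern rigid rotation. Guo, Pausader and Widmayer \cite{GPW} treated localized axisymmetric perturbations, and Ren and Tian \cite{RT} removed the symmetry. Both works rely on dispersion in $\R^3$. For periodic perturbations, fast rotation gives a long lifespan \cite{BMN}, whereas Corollary~\ref{cor:large} gives an infinite one.

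\subsection{The case of shear flows}
Nonlinear inviscid damping was proved for the planar Couette flow by Bedrossian and Masmoudi \cite{BM}, and for monotone shear flows in \cite{IJ,MZ}. The rates are algebraic and the data are Gevrey. For periodic perturbations, this regularity cannot be dispensed with \cite{LZ,DM}, in contrast with Theorem~\ref{thm:2d}. Guo and Luo \cite{GL} recently obtained damping for bounded vorticity, in an unconfined channel. In three dimensions, the streamwise-independent perturbations of the Couette flow are not damped by the Euler dynamics, and the known stability thresholds for the Navier--Stokes equations vanish with the viscosity \cite{BGM,WZ}.

\subsection{Further questions}
Our results have the following limitations.
\begin{itemize}
\item The background has infinite energy, as do rigid rotation and the Couette flow on an unbounded domain. We prove nothing about finite energy solutions.
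\item We expect the exponent in \eqref{eq:theta} to be optimal, for the reason given in \S\ref{ss:heur}, but we do not prove it.
\end{itemize}

\subsection{Organization of the article}
Section~\ref{sec:free} studies the free dynamics and proves Proposition~\ref{prop:nec} and Theorem~\ref{thm:2d}. The planar case serves as a model for the general proof. Section~\ref{sec:top} contains the top-order estimate. Section~\ref{sec:nonlin} derives the low-order estimate and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:large} by a Newton iteration.

Implicit constants may depend on $A,\Lambda,c,\tau,\theta,\varrho_0$ and on the indices $\alpha$ of the norms. They never depend on $t$ or $\nu$.

\section{The free dynamics and a model case}\label{sec:free}

\subsection{Co-moving variables}
Let $\T=\R^d/\Lambda$. For $X\in\T$, we set
\begin{equation}\label{eq:UVW}
V(t,X)=v(t,e^{tA}X),\qquad U=e^{-tA}V,\qquad W=e^{tA}V .
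\end{equation}
From now on $\nabla=\nabla_X$. The physical gradient is $D=e^{-tA}\nabla$, with symbol $i\xi$, where $\xi=\xi(k)=e^{-tA}k$. We put $\Delta_t=D\cdot D$ and $B=V\cdot D=U\cdot\nabla$. Equation \eqref{eq:pert} becomes
\begin{equation}\label{eq:V}
\partial_tV+AV+BV+Dq=\nu\Delta_tV,\qquad D\cdot V=0,
\end{equation}
or equivalently
\begin{equation}\label{eq:W}
\partial_tW+U\cdot\nabla W+\nabla q=\nu\Delta_tW,\qquad \dv U=0 .
\end{equation}
A Sobolev or Gevrey norm of $W$ is an anisotropic norm of $v$. In it, a derivative along the $j$-th axis carries the weight $e^{\lambda_jt}$.

All vector fields on $\T$ will be real and of zero mean. This is consistent because the products we form are of the type $Y_1\cdot\nabla Y_2$ with $\dv Y_1=0$. Frequencies therefore range over $\Gamma\setminus\{0\}$, where $|k|\gtrsim1$.

Let $P=P_t$ be the Fourier multiplier $I-\xi\otimes\xi/|\xi|^2$, let $Q=I-P$, and let $\Pi_t=e^{tA}P_te^{-tA}$. Then $\Pi_t$ is the projection onto $\{W:\dv(e^{-2tA}W)=0\}$ along gradients. We call $W$ \emph{admissible} if $W\in C^1([0,\infty);C^\infty(\T))$ and $\Pi_tW(t)=W(t)$. The letters $U$ and $V$ always denote the fields attached to $W$ by \eqref{eq:UVW}.

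Let $\Theta(t,s)$ be the multiplier $\exp(-\nu\int_s^t|e^{-t'A}k|^2\dd t')$. It is scalar, so it maps gradients to gradients. Hence, if $W$ is admissible and $\Pi_t(\partial_tW-\nu\Delta_tW-G)=0$, then
\begin{equation}\label{eq:duhamel}
W(t)=\Pi_t\Big(\Theta(t,0)W(0)+\int_0^t\Theta(t,s)G(s)\,\dd s\Big).
\end{equation}

\subsection{Mixing estimates}
Except in \S\ref{ss:waves}, we assume \eqref{eq:dio} and use the notation
$$\mu=\lambda_{d-1}>0,\qquad \gamma=-\lambda_d\geqslant\mu,\qquad n=\tau+1,\qquad N(t)=1+\nu e^{2\gamma t}.$$
The subscript $h$ denotes the first $d-1$ components of a vector. For $t\geqslant0$,
\begin{equation}\label{eq:xi}
|\xi_h|\leqslant e^{-\mu t}|k|,\qquad |\xi|\leqslant e^{\gamma t}|k| .
\end{equation}

\begin{lemm}\label{l:mix}
For $0\leqslant s\leqslant t$, the symbols of $\Pi_t$ and $\Theta(t,s)$ satisfy
\begin{equation}\label{eq:PiTheta}
|\Pi_t(k)|\lesssim|k|^n,\qquad 0\leqslant\Theta(t,s,k)\leqslant1,\qquad N(t)\Theta(t,s,k)\lesssim|k|^{2\tau}N(s).
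\end{equation}
If $\Pi_tW=W$, then
\begin{equation}\label{eq:UV}
e^{2\mu t}|\wh U(k)|+e^{\mu t}|\wh V(k)|+e^{(\gamma+2\mu)t}|\wh V_d(k)|\lesssim|k|^n|\wh W(k)| .
\end{equation}
\end{lemm}

\begin{proof}
We have $\Pi_t(k)z=z-k\,(\xi\cdot e^{-tA}z)/|\xi|^2$. By \eqref{eq:mix}, $|\Pi_t(k)|\leqslant1+|k|e^{\gamma t}/|\xi|\lesssim|k|^n$. Again by \eqref{eq:mix}, $\Theta(t,s,k)\leqslant e^{-b(N(t)-N(s))}$ with $b=c^2|k|^{-2\tau}/(2\gamma)$. Since $ye^{-by}\leqslant1/b$ for $y\geqslant0$, we get $N(t)\Theta\leqslant N(s)+1/b$. This proves \eqref{eq:PiTheta}.

By definition, $|\wh U_h|\leqslant e^{-2\mu t}|\wh W|$ and $|\wh V_h|\leqslant e^{-\mu t}|\wh W|$. From $k\cdot\wh U=0$ and \eqref{eq:dio}, we obtain $|\wh U_d|\leqslant|k||\wh U_h|/|k_d|\lesssim|k|^n|\wh U_h|$. Finally $V_d=e^{-\gamma t}U_d$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nec}}\label{ss:waves}
Let $v_0=z\cos(k\cdot X)$ with $k\in\Gamma\setminus\{0\}$ and $z\perp k$. The field $W=\Pi_tv_0$ solves \eqref{eq:W} with $\nu=0$, because $\partial_tW$ is a gradient and $U\cdot\nabla W=0$. As $\det e^{tA}=1$,
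$$\|v(t)\|_{L^\infty}=\frac{|\xi\times e^{-tA}z|}{|\xi|}=\frac{|e^{tA}(k\times z)|}{|\xi|}.$$
Choose $k$ not parallel to the first axis and $z$ such that $(k\times z)_1\ne0$. The right-hand side is then at least a positive multiple of $e^{(\lambda_1+\lambda_3)t}=e^{-\lambda_2t}$, which settles the case $\lambda_2\leqslant0$. If instead $k_3=0$, take $z$ along the third axis. Then $\|v(t)\|_{L^\infty}=e^{|\lambda_3|t}|z|$. \qed

\subsection{The planar case: proof of Theorem~\ref{thm:2d}}
Here $\gamma=\mu$. Set $j=n+3$, $M=j+12n$ and $\varepsilon=\|v_0\|_{H^M}$. The pressure in \eqref{eq:V} is orthogonal to all derivatives of $V$, and $\|U\|_{H^M}\leqslant e^{\gamma t}\|V\|_{H^M}$. The standard commutator estimate therefore gives
\begin{equation}\label{eq:energy2d}
\frac{\dd}{\dd t}\|V\|_{H^M}\leqslant\Big(\gamma+C\|\nabla U\|_{L^\infty}+Ce^{\gamma t}\|\nabla V\|_{L^\infty}\Big)\|V\|_{H^M}.
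\end{equation}
As usual, this estimate and its higher-order versions give local existence, and continuation as long as the bracket stays bounded.

Suppose that $\|W(t)\|_{H^j}\leqslant K\varepsilon$ on $[0,t_0]$, where $K>1$. By \eqref{eq:UV}, the bracket is at most $\mu+CK\varepsilon\leqslant2\mu$ if $K\varepsilon$ is small. Hence the top-order norm satisfies $\|W(t)\|_{H^M}\lesssim\varepsilon e^{3\mu t}$. By interpolation, $\|W(t)\|_{H^{j+2n}}\lesssim K\varepsilon e^{\mu t/2}$. Now \eqref{eq:duhamel} and Lemma~\ref{l:mix} yield
$$\|W(t)\|_{H^j}\lesssim\varepsilon+\int_0^te^{-2\mu s}\|W(s)\|_{H^{j+2n}}^2\,\dd s\lesssim\varepsilon+K^2\varepsilon^2 .$$
For $K$ large and then $\varepsilon$ small, the bound $K\varepsilon$ is improved to $K\varepsilon/2$. By continuity it holds for all times, and \eqref{eq:UV} concludes the proof. \qed

\subsection{What changes in three dimensions}\label{ss:heur}
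This paragraph is heuristic and is not used in the proofs. When $d=3$, the last term in the bracket of \eqref{eq:energy2d} has size $\varepsilon e^{(\gamma-\mu)t}=\varepsilon e^{\lambda_1t}$. This reflects a physical effect. The vorticity forms layers of thickness $e^{-\gamma t}$, across which the velocity changes by $\varepsilon e^{-\mu t}$, and such layers are subject to the Kelvin--Helmholtz instability. A disturbance of co-moving frequency $k$ has horizontal wave number at most $|k|e^{-\mu t}$. Its growth rate should thus be at most
\begin{equation}\label{eq:KH}
\varepsilon\min\big(e^{(\gamma-\mu)t},\,|k|e^{-2\mu t}\big).
\end{equation}
The time integral of \eqref{eq:KH} is of order $\varepsilon|k|^{(\gamma-\mu)/(\gamma+\mu)}$, and this exponent is the one in \eqref{eq:theta}. The energy estimate for the velocity only sees the first term in the minimum. We shall see both by estimating the displacement of the particles instead.

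\section{A top-order estimate for the displacement}\label{sec:top}

From now on $d=3$, so that \eqref{eq:theta} reads
$$\beta:=\theta(\gamma+\mu)-(\gamma-\mu)\in(0,2\mu].$$
Since $\min(y,y')\leqslant y^{1-\theta}y'^{\,\theta}$, we have
\begin{equation}\label{eq:min}
\min\big(e^{(\gamma-\mu)t},|k|e^{-2\mu t}\big)\leqslant e^{-\beta t}|k|^\theta .
\end{equation}

\subsection{Definitions and statement}
We shall use two elementary properties of the norms \eqref{eq:norm}:
\begin{align}
\|fg\|_{\varrho,\alpha}&\lesssim\|f\|_{\varrho,\alpha+2}\|g\|_{\varrho,\alpha}&&(\varrho,\alpha\geqslant0),\label{eq:prod}\\
\|f\|_{\varrho-\delta,\alpha+j}&\lesssim\delta^{-j/\theta}\|f\|_{\varrho,\alpha}&&(\delta>0,\ j\geqslant0,\ \alpha\in\R).\label{eq:loss}
\end{align}
The first one, for $f,g$ of zero mean, follows from the subadditivity of $|k|^\theta$ and Young's inequality.

As in \cite{LO,BM}, the radius will decrease with time. Set $\sigma(t)=\frac{\varrho_0}4(1+e^{-\beta t})$ and $\alpha_0=n+8$. For $s\in[0,\varrho_0/4]$, define
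$$\nn{W}_s=\sup_{t\geqslant0}N(t)\|W(t)\|_{\sigma(t)+s,\alpha_0},\qquad
\nn{F}^*_s=\sup_{t\geqslant0}e^{2\mu t}N(t)\|F(t)\|_{\sigma(t)+s,\alpha_0}.$$
The \emph{residual} of an admissible field $W$ is
$$F[W]=\Pi_t\big(\partial_tW-\nu\Delta_tW+U\cdot\nabla W\big).$$
It vanishes exactly when $W$ solves \eqref{eq:W}. The main result of this section solves the linearized equation, up to the term $Z\cdot\nabla F$, which will be quadratically small.

\begin{prop}\label{prop:top}
There are $\eta\in(0,1]$ and $C_0>0$ such that the following holds for all $s\in[0,\varrho_0/4]$. Let $W$ be admissible, let $F=F[W]$, and assume that $\nn W_s\leqslant\eta$ and $\nn F_s^*<\infty$. Then there are an admissible field $W^\sharp$ and a divergence free field $Z\in C^1([0,\infty);C^\infty(\T))$, both vanishing at $t=0$, such that, with $U^\sharp=e^{-2tA}W^\sharp$,
\begin{gather}
\Pi_t\big(\partial_tW^\sharp-\nu\Delta_tW^\sharp+U\cdot\nabla W^\sharp+U^\sharp\cdot\nabla W+F+Z\cdot\nabla F\big)=0,\label{eq:lin}\\
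\partial_tZ-\nu\Delta_tZ+U\cdot\nabla Z-Z\cdot\nabla U=U^\sharp,\label{eq:Z}\\
\|W^\sharp(t)\|_{\sigma(t)+s}+\|Z(t)\|_{\sigma(t)+s}\leqslant C_0e^{C_0t}\nn F_s^* .\label{eq:top}
\end{gather}
\end{prop}

The rest of the section is devoted to the proof. We write $\varrho=\varrho(t)=\sigma(t)+s$ and $f=e^{-tA}F$, so that $Pf=f$. Implicit constants are independent of $s$ and of $\eta\in(0,1]$. The value of $\eta$ is chosen in \S\ref{ss:energy}.

\subsection{The displacement equation}
By the definition of $F$, there is a periodic function $q$ with
\begin{equation}\label{eq:approx}
\partial_tV+AV+BV+Dq-\nu\Delta_tV=f .
\end{equation}
Apply $D\cdot$ to this equation and use $\partial_tD=-AD$. This gives
$$-\Delta_tq=2\dv(AU)+\sum_{i,j}\partial_iU_j\,\partial_jU_i .$$
By \eqref{eq:UV} and \eqref{eq:prod}, $\|D^2q\|_{\varrho,2}\lesssim\|\Delta_tq\|_{\varrho,2}\lesssim1$. Hence the Hessian $H=-A^2+D^2q$ of the total pressure satisfies
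\begin{equation}\label{eq:H}
\|H\zeta\|_\varrho\lesssim\|\zeta\|_\varrho .
\end{equation}
Thus $H$ stays bounded although $DV$ does not.

Let $J$ be the matrix with entries $A_{ij}+D_jV_i$, and set
$$\cD=\partial_t+B-\nu\Delta_t,\qquad S\zeta=2\nu\sum_j(D_j\zeta\cdot D)D_jV .$$
For $\nu=0$, the next identity is the classical equation for the Lagrangian displacement \cite{FR,Arn}. The inclusion of the viscous term in the definition of the displacement is reminiscent of the auxiliary unknown used for the Prandtl equations in \cite{DG}.

\begin{lemm}\label{l:jacobi}
If $V^\sharp=\cD\zeta-J\zeta$, then
$$\cD V^\sharp+JV^\sharp=\cD^2\zeta+H\zeta+S\zeta-\zeta\cdot Df .$$
\end{lemm}

\begin{proof}
In the physical variables, with $u=Ax+v$, we have $\cD=\partial_t+u\cdot\nabla_x-\nu\Delta_x$ and $J=\nabla_xu$, and \eqref{eq:approx} reads $\cD u=-\nabla_xp+f$. Differentiating gives $(\cD J)\zeta=-J^2\zeta-H\zeta+\zeta\cdot Df$. The Leibniz rule gives $\cD(J\zeta)=(\cD J)\zeta+J\cD\zeta-S\zeta$. It remains to substitute these two identities in $\cD V^\sharp+JV^\sharp=\cD^2\zeta-\cD(J\zeta)+J\cD\zeta-J^2\zeta$.
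\end{proof}

We therefore look for $\zeta=P\zeta$ such that
\begin{equation}\label{eq:jacobi}
P(\cD^2\zeta+H\zeta+S\zeta)=-f .
\end{equation}
Write $\dot P=\partial_tP$. Its symbol is bounded, since $\partial_t\xi=-A\xi$. Differentiating $P^2=P$ gives $\dot PP=Q\dot P$ and $P\dot P=\dot PQ$. The operator $B$ is skew-adjoint on $L^2(\T)$. We introduce
$$T=(\dot P+QB)P,\qquad\text{so that}\qquad T=QT,\quad T^*=(\dot P-PB)Q=PT^* ,$$
and we consider the linear system
\begin{equation}\label{eq:sys}
\left\{
\begin{aligned}
\partial_t\zeta-\nu\Delta_t\zeta+PB\zeta&=\dot P\zeta+\pi,\\
\partial_t\pi-\nu\Delta_t\pi+PB\pi&=\dot P\pi+T^*T\zeta-P(H+S)\zeta-f,
\end{aligned}\right.\qquad \zeta(0)=\pi(0)=0 .
\end{equation}

\begin{lemm}\label{l:sys}
A solution of \eqref{eq:sys} in $C^1([0,\infty);C^\infty(\T))$ satisfies $P\zeta=\zeta$, $P\pi=\pi$, $\cD\zeta=\pi+T\zeta$ and \eqref{eq:jacobi}.
\end{lemm}

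\begin{proof}
The system gives $(\partial_t-\nu\Delta_t+\dot P)Q\pi=0$ and $(\partial_t-\nu\Delta_t+\dot P)Q\zeta=Q\pi$. These are linear differential equations for each Fourier coefficient, so $Q\pi=Q\zeta=0$. The first equation of \eqref{eq:sys} then reads $\cD\zeta=\pi+T\zeta$. As $P\dot PP=0$, the second one gives
$$P\cD\pi=T^*T\zeta-P(H+S)\zeta-f .$$
If $P\chi=0$ at all times, then $P\partial_t\chi=-\dot P\chi$, and hence $P\cD\chi=-T^*\chi$. We apply this to $\chi=T\zeta$ and add the two identities.
\end{proof}

\subsection{Estimates on the coefficients}
The following lemma is the rigorous form of \eqref{eq:KH}. Define
$$r(t,k)=1+\eta e^{-\beta t}|k|^\theta,\qquad w_j(t,k)=e^{\varrho(t)|k|^\theta}r(t,k)^j .$$
We identify these symbols with the corresponding Fourier multipliers. The norm and the scalar product of $L^2(\T)$ are denoted by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

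\begin{lemm}\label{l:coef}
For $|j|\leqslant1$ and every smooth field $\chi$,
\begin{gather}
\|w_jT\chi\|+\|w_jT^*\chi\|\lesssim\|w_{j+1}\chi\|,\label{eq:T}\\
\|w_0SP\chi\|\lesssim\|w_1\chi\|+\sqrt\nu\,\|Dw_1\chi\|,\label{eq:S}\\
|\langle w_jB\chi,w_j\chi\rangle|\lesssim\eta e^{-\beta t}\big\||\nabla|^{\theta/2}w_j\chi\big\|^2.\label{eq:comm}
\end{gather}
\end{lemm}

\begin{proof}
We denote by $l$ the input frequency, by $k$ the output frequency, and by $m=k-l$ the frequency of the coefficient. All three are nonzero. Let $a(m)=N(t)|m|^{n+2}|\wh W(m)|$. The assumption $\nn W_s\leqslant\eta$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:a}
\sum_m|m|^3e^{\varrho|m|^\theta}a(m)\lesssim\eta .
\end{equation}
Since $|k|\lesssim|m||l|$ and $|l|\lesssim|m||k|$, we also have
\begin{equation}\label{eq:temp}
r(k)\lesssim|m|\,r(l),\qquad w_j(k)\lesssim|m|e^{\varrho|m|^\theta}w_j(l).
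\end{equation}

\emph{Proof of \eqref{eq:T}.} The terms containing $\dot P$ are harmless because $r\geqslant1$. The Fourier kernel of $QBP$ maps a vector $z\perp\xi(l)$ to
$$i\big(\wh V(m)\cdot\xi(l)\big)\,Q(k)z .$$
On the one hand, $\wh V(m)\cdot\xi(l)=\wh U(m)\cdot l$. By \eqref{eq:UV}, the kernel is thus $O(a(m)|l|e^{-2\mu t})$. On the other hand, incompressibility gives $\wh V(m)\cdot\xi(l)=\wh V(m)\cdot\xi(k)$ and $\xi(k)\cdot z=\xi(m)\cdot z$. The vector above is therefore equal to
$$i\,\frac{\big(\wh V(m)\cd\xi(k)\big)\,\big(\xi(m)\cdot z\big)}{|\xi(k)|^2}\,\xi(k),$$
and the kernel is bounded by $|\wh V(m)||\xi(m)|\lesssim a(m)e^{(\gamma-\mu)t}$. By \eqref{eq:min}, the kernel of $QBP$ is $O(\eta^{-1}a(m)r(l))$. That of its adjoint is then $O(\eta^{-1}a(m)r(k))$. Now \eqref{eq:T} follows from \eqref{eq:a}, \eqref{eq:temp} and Young's inequality.

\emph{Proof of \eqref{eq:S}.} The kernel of $SP$ maps $z\perp\xi(l)$ to a vector of length at most
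$$2\nu\,|\xi(l)|\,|z\cdot\xi(m)|\,|\xi(m)|\,|\wh V(m)| .$$
Using $|z\cdot\xi(m)|\leqslant|z||\xi(m)|$ and $\sqrt\nu e^{\gamma t}\leqslant N(t)$, we bound this by $C\sqrt\nu|\xi(l)|\,a(m)e^{(\gamma-\mu)t}|z|$. For a second bound, note that $z\perp\xi(l)$ implies $|z_3||\xi(l)|\leqslant|z||\xi_h(l)|$. By \eqref{eq:xi},
$$|\xi(l)|\,|z\cdot\xi(m)|\leqslant|z|\big(|\xi(l)||\xi_h(m)|+|\xi_h(l)||\xi(m)|\big)\leqslant2|z||l||m|e^{(\gamma-\mu)t}.$$
As $\nu e^{2\gamma t}\leqslant N(t)$, the length is also at most $Ca(m)|l|e^{-2\mu t}|z|$. By \eqref{eq:min}, the kernel is $O\big(\eta^{-1}a(m)(1+\sqrt\nu|\xi(l)|)r(l)\big)$, and we conclude as before.

\emph{Proof of \eqref{eq:comm}.} We claim that
$$|w_j(k)-w_j(l)|\,|l|\lesssim|m|^2e^{\varrho|m|^\theta}\,|l|^\theta w_j(l).$$
If $|m|\geqslant|l|/2$, this follows from \eqref{eq:temp}. Otherwise, on the segment $[l,k]$ we have $|\nabla\log w_j|\lesssim|l|^{\theta-1}$ and $w_j\lesssim e^{\varrho|m|^\theta}w_j(l)$, and the mean value theorem proves the claim. Since $B$ is skew-adjoint, $\langle w_jB\chi,w_j\chi\rangle=\langle[w_j,B]\chi,w_j\chi\rangle$. We estimate the commutator with the claim, the bound $|\wh U(m)|\lesssim e^{-2\mu t}a(m)$, and $|l|^\theta\lesssim|m|\,|l|^{\theta/2}|k|^{\theta/2}$. Then \eqref{eq:a} and $\beta\leqslant2\mu$ give \eqref{eq:comm}.
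\end{proof}

\subsection{Proof of Proposition~\ref{prop:top}}\label{ss:energy}
We first derive an a priori estimate for \eqref{eq:sys}. Set
$$g_1=w_0\pi,\qquad g_2=w_1\zeta,\qquad g=(g_1,g_2).$$
We pair $w_1$ times the first equation with $g_2$, and $w_0$ times the second equation with $g_1$. Since $Pg_i=g_i$, the projections in front of $B$, $H$ and $S$ disappear. We also have $\partial_tr\leqslant0$.

The transport terms are controlled by \eqref{eq:comm}. For the two coupling terms, we use \eqref{eq:T} twice:
\begin{align*}
|\langle w_1\pi,g_2\rangle|&\leqslant\|r^{1/2}g_1\|\,\|r^{1/2}g_2\|,\\
|\langle w_0T^*T\zeta,g_1\rangle|&\leqslant\|w_{-1/2}T^*T\zeta\|\,\|r^{1/2}g_1\|\lesssim\|r^{1/2}g_2\|\,\|r^{1/2}g_1\| .
\end{align*}
Here $\|r^{1/2}g\|^2=\|g\|^2+\eta e^{-\beta t}\||\nabla|^{\theta/2}g\|^2$. The remaining terms are handled by \eqref{eq:H}, \eqref{eq:S} and the boundedness of $\dot P$. Altogether,
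\begin{multline*}
\frac12\frac{\dd}{\dd t}\|g\|^2+\nu\|Dg\|^2\leqslant\Big(C_1\eta-\frac{\beta\varrho_0}4\Big)e^{-\beta t}\big\||\nabla|^{\theta/2}g\big\|^2\\
+C_1\big(\|g\|+\sqrt\nu\|Dg\|+\|f\|_\varrho\big)\|g\|,
\end{multline*}
where $C_1$ does not depend on $\eta$. We fix $\eta\in(0,1]$ such that $C_1\eta\leqslant\beta\varrho_0/4$. The term containing $\sqrt\nu\|Dg\|$ is absorbed by the dissipation. As $\|f\|_\varrho\lesssim e^{\gamma t}\nn F^*_s$, Gr\"onwall's lemma gives, for some $C_2>0$,
\begin{equation}\label{eq:g}
\|w_0\pi(t)\|+\|w_1\zeta(t)\|\lesssim e^{C_2t}\nn F_s^* .
\end{equation}

To construct a solution, we project \eqref{eq:sys} on the frequencies $|k|\leqslant R$. This projection commutes with $P$, $\dot P$ and the weights. The resulting finite-dimensional systems thus preserve the constraints $Q\zeta=Q\pi=0$ and obey \eqref{eq:g} uniformly in $R$. By Ascoli's theorem, a subsequence converges to a solution of \eqref{eq:sys} in $C^1([0,\infty);C^\infty(\T))$ satisfying \eqref{eq:g}.

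Now define
$$V^\sharp=\cD\zeta-J\zeta=\pi+T\zeta-J\zeta,\qquad W^\sharp=e^{tA}V^\sharp,\qquad Z=e^{-tA}\zeta .$$
These fields are $C^1$ in time and vanish at $t=0$, and $\dv Z=D\cdot\zeta=0$. Multiplying the definition of $V^\sharp$ by $e^{-tA}$ gives \eqref{eq:Z}. The left-hand side of \eqref{eq:Z} is divergence free, so $W^\sharp$ is admissible. By Lemmas~\ref{l:jacobi} and~\ref{l:sys},
$$P\big(\cD V^\sharp+JV^\sharp+f+\zeta\cdot Df\big)=0,$$
which is \eqref{eq:lin} after multiplication by $e^{tA}$. Finally, $\|J\zeta\|_\varrho\lesssim e^{(\gamma-\mu)t}\|\zeta\|_\varrho$ by \eqref{eq:UV} and \eqref{eq:prod}. Together with \eqref{eq:T} and \eqref{eq:g}, this proves \eqref{eq:top}. \qed

\section{Nonlinear exponential stability}\label{sec:nonlin}

We construct the solution by a Newton iteration with an approximate inverse, in the manner of Zehnder \cite{Zeh}; see \cite{MV} for a Newton scheme in the context of Landau damping. One step of the iteration is described by the following statement, in which $\eta$ is given by Proposition~\ref{prop:top}.

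\begin{prop}\label{prop:newton}
There are $C,\ell>0$ with the following property. Let $0<\delta\leqslant s\leqslant\varrho_0/4$, and let $W$ be admissible with
$$\nn W_s\leqslant\eta,\qquad \fe:=\nn{F[W]}_s^*\leqslant1 .$$
Then there is an admissible field $W^\sharp$ with $W^\sharp(0)=0$ and
$$\nn{W^\sharp}_{s-\delta}\leqslant C\delta^{-\ell}\fe,\qquad \nn{F[W+W^\sharp]}^*_{s-\delta}\leqslant C\delta^{-\ell}\fe^2 .$$
\end{prop}

We first deduce the main results from it, and prove it in \S\ref{ss:low}.

\subsection{Proof of Theorem~\ref{thm:main}}
Let $s_j=2^{-j}\varrho_0/4$. We start from the solution of the linearized problem,
$$W^0(t)=\Pi_t\Theta(t,0)v_0 .$$
The field $\partial_tW^0-\nu\Delta_tW^0$ is a gradient, so $F[W^0]=\Pi_t(U^0\cdot\nabla W^0)$. Since $\sigma(t)+s_0\leqslant3\varrho_0/4$, Lemma~\ref{l:mix}, \eqref{eq:prod} and \eqref{eq:loss} give
$$\nn{W^0}_{s_0}\lesssim\varepsilon,\qquad \nn{F[W^0]}^*_{s_0}\lesssim\varepsilon^2 .$$
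Given $W^j$, we apply Proposition~\ref{prop:newton} with $s=s_j$ and $\delta=s_{j+1}$, and set $W^{j+1}=W^j+W^\sharp$. Write $\fe_j=\nn{F[W^j]}^*_{s_j}$. For some $C\geqslant1$,
$$\nn{W^{j+1}-W^j}_{s_{j+1}}\leqslant C2^{\ell j}\fe_j,\qquad \fe_{j+1}\leqslant C2^{\ell j}\fe_j^2 .$$
The numbers $b_j=C2^{\ell(j+1)}\fe_j$ satisfy $b_{j+1}\leqslant b_j^2$ and $b_0\lesssim\varepsilon^2$. If $\varepsilon_0$ is small, then $\sum_jb_j\leqslant2b_0$, and by induction the hypotheses of Proposition~\ref{prop:newton} hold at every step.

Hence $W^j$ converges for $\nn\cdot_0$ to a field $W$ with $\nn W_0\lesssim\varepsilon$, and $F[W^j]\to0$ for $\nn\cdot_0^*$. We write \eqref{eq:duhamel} for $W^j$, with $G=F[W^j]-U^j\cdot\nabla W^j$, and pass to the limit:
$$W(t)=\Pi_t\Big(\Theta(t,0)v_0-\int_0^t\Theta(t,t')(U\cdot\nabla W)(t')\,\dd t'\Big).$$
Thus $W$ is smooth and solves \eqref{eq:W}. Uniqueness follows from the $L^2$ estimate for the difference of two smooth solutions of \eqref{eq:V}. Since $\gamma+2\mu=\lambda_1+3\lambda_2$, the bounds \eqref{eq:decay} follow from \eqref{eq:UV}.

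Now let $\nu=0$, and set $\Omega=\curl W$. As $\det e^{tA}=1$, we have $\Omega(t,X)=e^{-tA}\omega(t,e^{tA}X)$, and the vorticity equation reads
\begin{equation}\label{eq:Omega}
\partial_t\Omega+U\cdot\nabla\Omega=\Omega\cdot\nabla U .
\end{equation}
By \eqref{eq:UV} and \eqref{eq:prod}, $\|\partial_t\Omega\|_{\varrho_0/4}\lesssim\varepsilon^2e^{-2\mu t}$. This gives \eqref{eq:scatt}.

Finally, assume that $v_0\neq0$, so that $\Omega(0)\neq0$. Since $\|\nabla U\|_{L^\infty}$ is integrable in time, \eqref{eq:Omega} gives $\|\Omega(t)\|_{L^\infty}\gtrsim\|\Omega(0)\|_{L^\infty}$. In particular $\Omega_\infty\neq0$. This field is divergence free and has zero mean. If its first two components vanished, we would get $k_3\wh\Omega_{\infty,3}(k)=0$ for all $k$, and \eqref{eq:dio} would force $\Omega_\infty=0$. So they do not both vanish. As $\|\omega(t)\|_{L^\infty}\geqslant e^{\lambda_2t}\|\Omega_h(t)\|_{L^\infty}$, the last assertion holds for large $t$. On bounded time intervals it holds because $\omega(t)\neq0$. \qed

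\subsection{Proof of Corollary~\ref{cor:large}}
If $A$ is traceless and $\det A<0$, then $\lambda_2>0$. For $k\in\Z^3\setminus\{0\}$, the set of unit vectors $z$ with $|k\cdot z|<|k|^{-3}$ has measure $O(|k|^{-4})$. By the Borel--Cantelli lemma, for almost every $A$ the contracting eigenvector satisfies \eqref{eq:dio} with $\tau=3$. We apply Theorem~\ref{thm:main} with $\theta=1$ to the datum $v_0/\kappa$ and the viscosity $\nu/\kappa$, for $\kappa$ large. If $\tilde u$ is the resulting solution of \eqref{eq:NS}, then $u(t,x)=\kappa\tilde u(\kappa t,x)$ has the required properties. \qed

\subsection{The low-order estimate: proof of Proposition~\ref{prop:newton}}\label{ss:low}
Let $F=F[W]$, and let $W^\sharp$ and $Z$ be given by Proposition~\ref{prop:top}. We must remove the factor $e^{C_0t}$ from \eqref{eq:top}. As in the planar case, mixing achieves this at the cost of some regularity.

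Set $\bar\varrho(t)=\sigma(t)+s-\delta/2$ and
$$G_1=-U\cdot\nabla W^\sharp-U^\sharp\cdot\nabla W-F-Z\cdot\nabla F,\qquad G_2=U^\sharp-U\cdot\nabla Z+Z\cdot\nabla U .$$
By \eqref{eq:lin}, \eqref{eq:Z} and \eqref{eq:duhamel}, we have $W^\sharp=\Pi_tY$, where
\begin{equation}\label{eq:YZ}
Y(t)=\int_0^t\Theta(t,t')G_1(t')\,\dd t',\qquad Z(t)=\int_0^t\Theta(t,t')G_2(t')\,\dd t' .
\end{equation}
Consider the quantities
$$E(t)=\|Y(t)\|_{\bar\varrho(t)}+\|Z(t)\|_{\bar\varrho(t)},\qquad E^+(t)=\|W^\sharp(t)\|_{\bar\varrho(t),n}+\|Z(t)\|_{\bar\varrho(t),n}.$$
Every term of $G_1$ contains one of the factors $U$, $W$ or $F$, which accounts for the weight $N(t)$ in the next inequality. From \eqref{eq:UV}, \eqref{eq:prod} and the hypotheses, we get
\begin{equation}\label{eq:G}
N(t)\|G_1(t)\|_{\bar\varrho(t)}+\|G_2(t)\|_{\bar\varrho(t)}\lesssim e^{-2\mu t}\big(\fe+E^+(t)\big).
\end{equation}
By \eqref{eq:top} and \eqref{eq:loss}, $E^+$ is locally bounded, and hence so is $E$.

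To estimate $E^+$, we split the frequencies at $|k|=e^{\mu t/(2n)}$. Below this value, $|k|^n|\Pi_t(k)|\lesssim e^{\mu t}$, and the contribution is $O(e^{\mu t}E(t))$. Above it, $e^{C_0t}\leqslant|k|^{2nC_0/\mu}$. By \eqref{eq:top}, the contribution is then at most
$$C\fe\,\sup_k|k|^{n+2nC_0/\mu}e^{-\delta|k|^\theta/2}\lesssim\delta^{-\ell_1}\fe,\qquad \ell_1=\frac{n+2nC_0/\mu}\theta .$$
Therefore
\begin{equation}\label{eq:split}
E^+(t)\lesssim e^{\mu t}E(t)+\delta^{-\ell_1}\fe .
\end{equation}
The radius $\bar\varrho$ is decreasing and $\Theta\leqslant1$, so \eqref{eq:YZ}, \eqref{eq:G} and \eqref{eq:split} give
$$E(t)\lesssim\delta^{-\ell_1}\fe+\int_0^te^{-\mu t'}E(t')\,\dd t' .$$
By Gr\"onwall's lemma, $E(t)\lesssim\delta^{-\ell_1}\fe$ for all $t\geqslant0$.

We insert this bound in \eqref{eq:split} and \eqref{eq:G}, and use all of \eqref{eq:PiTheta} in the formula for $W^\sharp$:
$$N(t)\|W^\sharp(t)\|_{\bar\varrho(t),-n-2\tau}\lesssim\int_0^tN(t')\|G_1(t')\|_{\bar\varrho(t')}\,\dd t'\lesssim\delta^{-\ell_1}\fe .$$
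Giving up another $\delta/2$ of radius in \eqref{eq:loss}, we obtain, for some $\ell_2>0$ and with $\alpha_1=\alpha_0+2n+2$,
\begin{equation}\label{eq:final}
N(t)\|W^\sharp(t)\|_{\sigma(t)+s-\delta,\alpha_1}+\|Z(t)\|_{\sigma(t)+s-\delta,\alpha_1}\lesssim\delta^{-\ell_2}\fe .
\end{equation}
This contains the first estimate of the proposition. For the second, \eqref{eq:lin} shows that
$$F[W+W^\sharp]=\Pi_t\big(U^\sharp\cdot\nabla W^\sharp-Z\cdot\nabla F\big).$$
We apply Lemma~\ref{l:mix}, \eqref{eq:prod} and \eqref{eq:final}, and use \eqref{eq:loss} for the $n+1$ additional derivatives falling on $F$. This gives
$$e^{2\mu t}N(t)\|F[W+W^\sharp](t)\|_{\sigma(t)+s-\delta,\alpha_0}\lesssim\big(\delta^{-2\ell_2}+\delta^{-\ell_2-(n+1)/\theta}\big)\fe^2,$$
which completes the proof. \qed

\end{document}
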